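\documentclass[a4paper,10pt]{article}

\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Sha}{\textup{\fontencoding{OT2}\fontfamily{wncyr}\selectfont SH}}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\disc}{disc}

\title{Unirationality theorems for quadric bundles over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $k$ be a number field. Assuming that Tate--Shafarevich groups of hyperelliptic Jacobians over $k$ are finite, we prove that every smooth quadric bundle of relative dimension at least $2$ over $\PP^1_k$ with a rational point is $k$-unirational. There is no bound on the number of singular fibres and no genericity condition. Under the same assumption, a quadratic form over $k(t)$ which is isotropic over the completion at every closed point of the line becomes isotropic after a substitution $t=\psi(w)$. Both results come from an unconditional theorem, proved by arithmetic duality, which produces Jacobians whose $2$-Selmer group is generated by the rational $2$-torsion and one prescribed class.
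\end{abstract}

\section{Introduction}

The arithmetic of homogeneous spaces of connected linear groups over a number field $k$ rests on duality in Galois cohomology. For connected stabilizers, the Hasse principle and weak approximation are described by Borovoi's theorem \cite{Bor}. The Poitou--Tate sequence for complexes of tori, due to Demarche \cite{Dem}, gives access to strong approximation. Moreover, as soon as such a space has a rational point, it is $k$-unirational.

The next varieties to consider are one-parameter families of homogeneous spaces, and first of all families of quadrics $X\to\PP^1_k$. Call a closed fibre \emph{split} if it has a geometrically integral component of multiplicity one. If $X$ is smooth and projective and all fibres are split, then $X$ satisfies the Hasse principle and weak approximation (see \cite{CTSS} and \cite{Sko}). The fibres are always split in relative dimension at least $3$.

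Unirationality is much less well understood. By Tsen's theorem, $X$ is geometrically rational. Whether a smooth geometrically rational variety with a rational point is unirational over its ground field is an old open question (see \cite{CT}). For quadric bundles over the line, the answer is positive over local fields, by a theorem of Koll\'ar (\cite{Kol}, Corollary 1.8).

Over number fields, the known constructions of rational multisections require few singular fibres. For conic bundles, we mention the work of Mestre \cite{Mes}, and the theorem of Koll\'ar and Mella \cite{KM}, which allows seven singular fibres. In higher dimension, Massarenti treats a general quadric bundle whose discriminant has odd degree less than $4\dim X$ (\cite{Mas}, Theorem 1.1).

The aim of this text is to settle the question for all smooth quadric bundles of relative dimension at least $2$, under the following case of the standard finiteness conjecture.

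\begin{quote}
$(\mathrm H_k)$ \ For every hyperelliptic curve over $k$ with a rational Weierstrass point, the $2$-primary part of the Tate--Shafarevich group of its Jacobian is finite.
\end{quote}

We first fix some notation. The absolute Galois group of a field $K$ is written $\Gamma_K$. For an \'etale algebra $A$, we put $A^*/2:=A^*/A^{*2}$. If $A$ is a $k$-algebra and $v$ is a place of $k$, we put $A_v:=A\otimes_k k_v$. For a closed point $P$ of $\PP^1_k$, the completion of $k(t)$ at $P$ is $k(t)_P$. A \emph{rational extension} of $k(t)$ is an extension $k(w)/k(t)$ given by a non-constant substitution $t=\psi(w)$.

The main results are as follows.

\begin{thm}[Theorem \ref{theo uni}]
Assume $(\mathrm H_k)$. Let $X$ be a smooth projective integral $k$-variety with a morphism $X\to\PP^1_k$ whose generic fibre is a smooth quadric of dimension $e\geq2$. If $e=2$, assume that the fibres are split. Then the following are equivalent:
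\begin{itemize}
\item $X$ is $k$-unirational;
\item $X(k)\neq\emptyset$;
\item $X(k_v)\neq\emptyset$ for every place $v$.
\end{itemize}
\end{thm}

\begin{rem}
If a quadric bundle over a curve has smooth total space, its fibres have corank at most $1$. In relative dimension at least $2$, they are therefore split. So the theorem applies to all such bundles over $\PP^1_k$, for instance to every smooth hypersurface of bidegree $(a,2)$ in $\PP^1\times\PP^n$, for any $a$ and any $n\geq3$.
\end{rem}

We also obtain a Hasse--Minkowski theorem over $k(t)$, valid up to a rational extension. It gives unirationality for families of other homogeneous spaces of orthogonal groups (Corollary \ref{cor homog}).

\begin{thm}[Theorem \ref{theo HM}]
Assume $(\mathrm H_k)$. Let $q$ be a non-degenerate quadratic form over $k(t)$ whose Witt index over $k(t)_P$ is at least $r$ for every closed point $P$. Then $q$ has Witt index at least $r$ over some rational extension of $k(t)$.
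\end{thm}

\begin{rem}
These results have two limitations. They are conditional: $(\mathrm H_k)$ is used once, in Corollary \ref{cor Kummer}. And they do not cover conic bundles. A conic and the associated quaternion norm form are isotropic over the same fields, so removing the hypothesis on the fibres for $e=2$ would include that open case.
\end{rem}

For a bundle of quadric surfaces, the obstruction to a section is a Brauer class on the discriminant curve. It is described by an element $\delta$ of the \'etale algebra $B$ defined by the discriminant. We kill it by making $\delta$ the class of a rational point on an auxiliary Jacobian. This is the role of the following unconditional statement.

\begin{thm}[Theorem \ref{theo Sel}]
Let $f\in k[t]$ be monic, separable and non-constant, and let $B=k[t]/(f)$. Let $\delta\in B^*$ have all its components but one equal to $1$. Then there exist a Laurent polynomial $\varphi(u)$ and $d\in k^*$ such that the $2$-Selmer group of the Jacobian of
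$$y^2=d\,u\,f(\varphi(u))$$
is generated by $\delta$ and the classes of the rational points of order $2$.
\end{thm}

Several ideas come from earlier work. Shrinking a Selmer group and then appealing to the Cassels--Tate pairing is Swinnerton-Dyer's method. For quadratic twists, see Mazur and Rubin \cite{MR}, Harpaz and Skorobogatov \cite{HS}, Morgan \cite{Mor}, and Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CSS}. We borrow from \cite{MR} and \cite{HS} the use of places where the discriminant has valuation $1$. Killing a class on a fibre product of two double covers of the line is familiar from the theory of visibility (Bruin \cite{Bru}; see also Fisher \cite{Fis}). The main difficulty here is that the Galois group of $f$ is arbitrary, and that the Galois module of $2$-torsion points is not semisimple. We overcome it by the choice of $\varphi$, and by twisting at primes which have even residue degrees over $B$.

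The text is organized as follows. Section \ref{sec prel} recalls explicit $2$-descent, and Section \ref{sec loc} contains the local computations. The function $\varphi$ is constructed in Section \ref{sec phi}. The theorem on Selmer groups is proved in Section \ref{sec Sel}. In Section \ref{sec app} we deduce the results on Brauer classes, quadratic forms and unirationality.

\section{Some preliminaries on hyperelliptic Jacobians}
\label{sec prel}

Let $K$ be a field of characteristic $0$. Let $F\in K[u]$ be monic and separable, of positive even degree, with $F(0)\neq0$. Denote by $\Omega$ its set of roots, by $A$ the algebra $K[u]/(F)$, and by $\theta\in A$ the class of $u$. We view elements of $A$ as Galois-equivariant functions on $\Omega$. For $I\subset\Omega$, put $F_I:=\prod_{\omega\in I}(u-\omega)$.

For $d\in K^*$, let $H_d$ be the smooth projective curve with equation
$$y^2=d\,u\,F(u),$$
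and let $J_d$ be its Jacobian. The following facts are in \cite{Sch} and in Section 4 of \cite{Sto}.

The module $J_d[2]$ does not depend on $d$. It is the group of subsets of $\Omega\cup\{0\}$ of even cardinality, and the Weil pairing is the parity of the intersection. Hence $H^1(K,J_d[2])$ is the kernel of the norm map $(A\times K)^*/2\to K^*/2$. We identify this kernel with $A^*/2$ by $\xi\mapsto(\xi,N_{A/K}\xi)$. Write
$$\Lambda_d(K)\subset A^*/2$$
for the image of $J_d(K)/2$ under the Kummer map.

The map $I\mapsto\sum_{\omega\in I}\big((\omega,0)-\infty\big)$ is an isomorphism from the group of $\Gamma_K$-stable subsets of $\Omega$ onto $J_d[2](K)$. The Kummer class $\kappa_I\in\Lambda_d(K)$ of this point is given by
\begin{equation}
\label{kappa}
\begin{array}{c|cc}
 & \text{on } I & \text{on } \Omega\setminus I\\ \hline
|I| \text{ even} & -d\,\theta\,F_{\Omega\setminus I}(\theta) & F_I(\theta)\\
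|I| \text{ odd} & \theta\,F_{\Omega\setminus I}(\theta) & -d\,F_I(\theta)
\end{array}
\end{equation}

The link with the Brauer group is the following result of Creutz and Viray.

\begin{prop}[\cite{CV}, Theorem 1.7]
\label{prop CV}
For $\xi\in A^*$, the class
$$b(\xi):=\Cor_{A(u)/K(u)}(\xi,u-\theta)+(N_{A/K}\xi,u)\in\Br K(u)$$
restricts to an element of $\Br H_d$. This element is zero if and only if $\xi\in\Lambda_d(K)$.
\end{prop}

When $K=k$ is a number field, we denote the $2$-Selmer group of $J_d$ by
$$W_d:=\{\xi\in A^*/2 \ :\ \xi\in\Lambda_d(k_v)\text{ for every place } v\}.$$
It is a finite group.

\section{Local results}
\label{sec loc}

In this section $K=k_v$ is a completion of $k$. For $v$ finite, $\mathcal O_v$ is its ring of integers. The first lemma is standard.

\begin{lem}[\cite{Sto}, Section 4]
\label{lem units}
Let $v$ be a finite odd place. Suppose that $F\in\mathcal O_v[u]$, that $v(\disc(uF))\leq1$, and that $v(d)$ is even. Then $\Lambda_d(k_v)$ is the group of classes of units.
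\end{lem}

Call $v$ \emph{good} if it is finite and odd, $F\in\mathcal O_v[u]$, and $\disc(uF)$ is a unit. Then $A$ is a product of unramified extensions $A_c$ of $k_v$, indexed by the orbits $c$ of Frobenius on $\Omega$. The \emph{support} of $\xi\in A^*/2$ is the union of the orbits on which $\xi$ has odd valuation. If $\eta$ is the class of a unit, we define $\chi_c(\eta)\in\F_2$ to be $0$ when $\eta$ is a square in $A_c$, and $1$ otherwise.

\begin{lem}
\label{lem twist}
Suppose that $v$ is good and that $v(d)$ is odd. Let $\xi\in\Lambda_d(k_v)$ have support $I$, with $|I|$ even. Then $\xi=\kappa_I$. In particular, $\xi=1$ if $I=\emptyset$.
\end{lem}

\begin{proof}
By (\ref{kappa}), the support of $\kappa_I$ is $I$ if $|I|$ is even, and $\Omega\setminus I$ if $|I|$ is odd. Since $|\Omega|$ is even, the classes $\kappa_I$ have pairwise distinct supports. Since $v$ is odd, the groups $J_d(k_v)/2$ and $J_d[2](k_v)$ have the same order. So the $\kappa_I$ exhaust $\Lambda_d(k_v)$, and the lemma follows.
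\end{proof}

For every place $v$, the Weil pairing induces the local Tate pairing
$$\langle\ ,\ \rangle_v : A^*/2\times A^*/2\to\F_2,$$
which does not depend on $d$. The subgroup $\Lambda_d(k_v)$ is isotropic for every $d$. When $F$ is defined over $k$, two global classes $\xi,\eta$ satisfy the reciprocity law $\sum_v\langle\xi,\eta\rangle_v=0$ (see \cite{Mil}, I.3 and I.4).

\begin{lem}
\label{lem pairing}
Suppose that $v$ is good. Let $\xi$ have support $I$, with $|I|$ even, and let $\eta$ be the class of a unit. Then
$$\langle\xi,\eta\rangle_v=\sum_{c\subset I}\chi_c(\eta).$$
\end{lem}

\begin{proof}
By the description of the Weil pairing, $\langle\xi,\eta\rangle_v$ is the sum of the Hilbert symbols $(\xi,\eta)$ in the fields $A_c$ and of the Hilbert symbol $(N\xi,N\eta)$ in $k_v$. The last symbol vanishes, because $N\xi$ and $N\eta$ have even valuation.
\end{proof}

\section{Global results: choice of a base change}
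\label{sec phi}

In this section and the next, $f\in k[t]$ is monic, separable and non-constant, with splitting field $k_0$. We write $f=\prod_jf_j$ for its factorization into irreducibles, and put
$$B:=k[t]/(f)=\prod_jB_j.$$
The class of $t$ in $B$ is $\tau$. We fix $\delta\in B^*$.

We consider Laurent polynomials of the form
$$\varphi(u)=\lambda\,u^{-m/2}R(u),$$
where $m\geq8$ is divisible by $4$, the constant $\lambda\in k^*$ is a square, and $R\in k[u]$ is monic of degree $m$ with $R(0)=1$. We put
$$F(u):=\prod_{f(x)=0}\big(R(u)-\lambda^{-1}x\,u^{m/2}\big).$$
This is a monic polynomial of even degree with $F(0)=1$. When it is separable, we use the notation of Section \ref{sec prel}.

The set $\Omega$ is the disjoint union of the \emph{fibres} $\Omega_x:=\varphi^{-1}(x)$, where $x$ runs through the roots of $f$. The algebra $A$ is a $B$-algebra of rank $m$ via $\tau\mapsto\varphi(\theta)$, and we write $A=\prod_jA_j$ accordingly. We have $N_{A/B}\theta=1$. We denote by $\overline B$ the image of $B^*$ in $A^*/2$.

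The function $\lambda^{-1}u^{m/2}$ is a square. This has three consequences.
\begin{itemize}
\item The functions $F$ and $f(\varphi)$ have the same class in $k(u)^*/2$.
\item For $\varepsilon\in B^*$, the norm $N_{A/k}\varepsilon$ is a square since $m$ is even, and the projection formula gives
\begin{equation}
\label{bdelta}
b(\varepsilon)=\Cor_{B(u)/k(u)}\big(\varepsilon,\varphi(u)-\tau\big).
\end{equation}
\item Let $I$ be a Galois-stable union of fibres, over $k$ or over a completion. By (\ref{kappa}),
\begin{equation}
\label{kappa fibres}
\kappa_I=\gamma\, d\,\theta \ \text{ on } I,\qquad \kappa_I=\gamma\ \text{ on }\Omega\setminus I,
\end{equation}
where $\gamma$ lies in $B^*$, respectively $B_v^*$. Up to sign, the values of $\gamma$ are products of differences of roots of $f$.
\end{itemize}

\begin{prop}
\label{prop phi}
There exist $\varphi$ as above with $F$ separable, a finite set $S_0$ of places containing the archimedean and dyadic ones, and a finite set $T$ of places disjoint from $S_0$, with the following properties.
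\begin{enumerate}
\item[(a)] For $v\in S_0$, the element $\delta$ is a square in $A_v$.
\item[(b)] Outside $S_0$, the polynomials $f$ and $R$ are integral, and $\lambda$, $\disc f$ and $\delta$ are units. The ring of $S_0$-integers of $k$ is principal.
\item[(c)] For $v\in T$, we have $v(\disc F)=1$. The group $\Gal(k(\Omega)/k_0)$ is the full product $\prod_x\mathfrak S(\Omega_x)$ of the symmetric groups of the fibres. It is generated by the inertia groups above $T$. In particular, each $A_j$ is a field.
\item[(d)] For every $j$, the component $\theta_j$ does not lie in $B_j^*A_j^{*2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with a set $S_0$ for which the conditions of (b) on $f$, $\delta$ and the ring of integers hold. For $v\in S_0$, choose a finite extension $E_v/k_v$ such that $\delta$ is a square in $B\otimes_kE_v$. Choose $m\geq8$ divisible by $4$ and by all the degrees $[E_v:k_v]$. Let $C_v$ be the product of copies of $E_v$ which has degree $m$.

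Now add to $S_0$ four finite places $v_0,v_1,v_2,v_3$ which split completely in the field generated over $k_0$ by the $\sqrt{\delta(x)}$. Let $C_{v_1}$ be a field of degree $m$ over $k_{v_1}$. Let $C_{v_2}$ be the product of $k_{v_2}$ and a field of degree $m-1$. Let $C_{v_3}:=k_{v_3}^m$.

For $v\in S_0\setminus\{v_0\}$, choose a generator $\rho_v$ of the algebra $C_v$ with norm $1$. This is possible because rational points are Zariski dense in the norm one torus. At $v_3$, we require that the ratio of the first two coordinates of $\rho_v$ be a non-square. Let $R_v$ be the characteristic polynomial of $\rho_v$. Then $R_v(0)=1$.

Suppose that $|\lambda|_v$ is large enough and that $R$ is close enough to $R_v$, for all $v\in S_0\setminus\{v_0\}$. By continuity of roots and Krasner's lemma, $F$ is separable, and $A_v\cong B\otimes_kC_v$ with $\theta$ close to $1\otimes\rho_v$. This gives (a); at $v_0,\dots,v_3$, the element $\delta$ is already a square in $B_v$. The place $v_3$ gives (d). The places $v_1$ and $v_2$ show that $\Gal(k(\Omega)/k_0)$ acts doubly transitively on each fibre. By Dirichlet's theorem, we may take for $\lambda$ the square of an $S_0$-unit. We fix such a $\lambda$.

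Next we choose $T$. Let $c=(c_1,\dots,c_{m-1})$ be the free coefficients of $R$, and let $D(c)$ be its discriminant. Write $D_x(c)$ for the result of replacing $c_{m/2}$ by $c_{m/2}-\lambda^{-1}x$ in $D(c)$. The resultant of two factors of $F$ is $\pm(\lambda^{-1}(x-x'))^m$. So $\disc F$ is the product of $\prod_xD_x(c)$ and an $S_0$-unit.

The hypersurface $D=0$ is geometrically irreducible. Indeed, it is parametrized by the polynomials $(u-a)^2g(u)$ with $g$ monic and $g(0)=a^{-2}$. At its general point, $R$ has exactly one double root, which is non-zero, so $\partial D/\partial c_{m/2}\neq0$. The hypersurface is not invariant under any non-zero translation of $c_{m/2}$, because $u^{-m/2}R(u)$ has finitely many critical values. Hence the hypersurfaces $D_x=0$ are pairwise distinct.

For each $j$, fix a root $x$ of $f_j$. There is a point over $\overline k$ at which $D_x$ vanishes, while $\partial D_x/\partial c_{m/2}$ and the $D_{x'}$ for $x'\neq x$ do not. Choose a place $\ell_j\notin S_0$ which splits completely in a number field containing $k_0$ and the coordinates of this point. Require also that these coordinates be integral, and these non-zero values be units, above $\ell_j$. Adding a uniformizer to $c_{m/2}$ gives a point over $\mathcal O_{\ell_j}$ at which $\disc F$ has valuation $1$. We take the $\ell_j$ distinct, and let $T$ be the set of these places.

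By strong approximation away from $v_0$, there is a polynomial $R$ with $S_0$-integral coefficients which satisfies our conditions at $S_0\setminus\{v_0\}$ and at $T$. Then (b) holds. An inertia group above $\ell_j$ is generated by a transposition in the fibre over a root of $f_j$. By double transitivity, its conjugates are all the transpositions in all the fibres over the roots of $f_j$. This proves (c).
\end{proof}

We fix $\varphi$, $S_0$ and $T$ as in the proposition.

\begin{defi}
An element $d\in k^*$ is \emph{admissible} if $v(d)$ is even for $v\in T$, and if $\delta$ is a square in $A_v$ for every $v\notin S_0$ such that $v(d)$ is odd.
\end{defi}

\begin{lem}
\label{lem delta}
If $d$ is admissible, then $\delta\in W_d$.
\end{lem}

\begin{proof}
We need only consider a place $v\notin S_0$ with $v(d)$ even. By Proposition \ref{prop CV}, we must show that $b(\delta)$ vanishes on $H_d\times_kk_v$. By Lichtenbaum's duality \cite{Lic}, a Brauer class on a smooth projective curve over a $p$-adic field is zero if it vanishes at all closed points. By continuity, it suffices to consider affine points $(u,y)$ with $y\neq0$, defined over a finite extension $K$ of $k_v$.

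The algebra $B\otimes_kK$ is unramified over $K$, and $\delta$ is a unit in it. By (\ref{bdelta}), it is enough to show that $\varphi(u)-x$ has even valuation for each root $x$ of $f$.

If $u$ is not a unit, this valuation is a multiple of the even integer $m/2$. If $u$ is a unit, then $\varphi(u)$ is integral, and it is congruent to at most one root $x$. For this root, $\varphi(u)-x$ has the same valuation as $F(u)=y^2/(du)$, which is even.
\end{proof}

\section{Global results: Selmer groups}
\label{sec Sel}

The aim of this section is to prove Theorem \ref{theo Sel}. We first control $W_d\cap\overline B$, and then the image of $W_d$ modulo $\overline B$.

\subsection{Generalities}
\label{subsec gen}

Let $d$ be admissible. Let $S\supset S_0$ be a finite set of places, disjoint from $T$, such that $v(d)$ is even and $v(\disc F)\leq1$ for all $v\notin S$. Let $L$ be the maximal abelian extension of $k_0$ of exponent $2$ which is unramified outside $S$. It is finite and Galois over $k$. Put $M:=L(\Omega)$. Since $L/k$ is unramified at $T$, Proposition \ref{prop phi}(c) gives
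\begin{equation}
\label{Gal}
\Gal(M/L)=\prod_x\mathfrak S(\Omega_x).
\end{equation}

By Lemma \ref{lem units}, an element $\xi\in W_d$ has even valuation at all primes of $A$ outside $S$. So the values of $N_{A/B}\xi$ are squares in $L$. The same holds for $\xi=\theta$, whose norm is $1$.

Let $\mathfrak h_x$ be the space of vectors of even weight in $\F_2^{\Omega_x}$, modulo the constant vectors. It is an absolutely simple $\mathfrak S(\Omega_x)$-module. For $\xi$ in the group generated by $W_d$ and $\theta$, the action of $\Gamma_M$ on the square roots $\sqrt{\xi(\omega)}$, for $\omega\in\Omega_x$, defines a homomorphism
$$s_x(\xi):\Gamma_M\to\mathfrak h_x.$$

\begin{lem}
\label{lem indep}
The map $(s_x(\theta))_x:\Gamma_M\to\prod_x\mathfrak h_x$ is surjective.

Suppose moreover that $\varepsilon\in W_d$ and $j$ are such that neither $\varepsilon_j$ nor $\varepsilon_j\theta_j$ lies in $B_j^*A_j^{*2}$. Let $x_1$ be a root of $f_j$. Then the map
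$$\big((s_x(\theta))_x,\ s_{x_1}(\varepsilon)\big):\Gamma_M\to\Big(\prod_x\mathfrak h_x\Big)\times\mathfrak h_{x_1}$$
is surjective.
\end{lem}

\begin{proof}
The image is a submodule for the group (\ref{Gal}). The modules $\mathfrak h_x$ are absolutely simple and pairwise non-isomorphic. So it is enough to show that the maps $s_x(\theta)$, $s_{x_1}(\varepsilon)$ and $s_{x_1}(\varepsilon\theta)$ are non-zero. By Proposition \ref{prop phi}(d) and the hypothesis, this follows from the next assertion: if $x$ is a root of $f_i$ and $s_x(\xi)=0$, then $\xi_i\in B_i^*A_i^{*2}$.

To prove the assertion, identify $B_i$ with $k(x)$, and $A_i^*/2$ with $H^1(k(x),\F_2^{\Omega_x})$. Let $Q$ be the quotient of $\F_2^{\Omega_x}$ by the constants. If $s_x(\xi)=0$, the image of $\xi_i$ in $H^1(k(x),Q)$ is inflated from $\Gal(M/k(x))$. By (\ref{Gal}), this group contains the alternating group $\mathfrak A_m$ of $\Omega_x$ as a normal subgroup.

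We have $H^0(\mathfrak A_m,Q)=0$. By Shapiro's lemma, $H^1(\mathfrak A_m,Q)$ is the kernel of
$$H^2(\mathfrak A_m,\F_2)\to H^2(\mathfrak A_{m-1},\F_2).$$
This kernel is zero, because the unique non-split double cover of $\mathfrak A_m$ is still non-split over $\mathfrak A_4$. By inflation--restriction, $H^1(\Gal(M/k(x)),Q)=0$. Hence $\xi_i$ comes from $H^1(k(x),\F_2)=B_i^*/2$.
\end{proof}

We shall use this lemma as follows. Let $g\in\Gamma_k$, and let $c$ be an orbit of $g$ on $\Omega$. For $\omega\in c$, define $\chi_c(\xi)\in\F_2$ by the action of $g^{|c|}$ on $\sqrt{\xi(\omega)}$. If $g$ is a Frobenius element at a good place where $\xi$ is a unit, this agrees with the notation of Section \ref{sec loc}.

Replacing $g$ by $gh$, with $h\in\Gamma_M$, does not change the orbits. It adds to $\chi_c(\xi)$ the sum of the signs by which $h$ acts on the $\sqrt{\xi(\omega)}$, for $\omega\in c$. If $c$ meets each fibre in an even number of points, this sum depends only on the elements $s_x(\xi)(h)$.

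\subsection{The classes coming from $B$}

From now on, we assume that all components of $\delta$ but one are equal to $1$.

\begin{prop}
\label{prop old}
There is an admissible $d$ such that $W_d\cap\overline B=\{1,\delta\}$.
\end{prop}

\begin{proof}
Take $S$, $L$ and $M$ as in \S\ref{subsec gen} for the admissible element $1$. Let $V\subset B^*/2$ be the finite group of classes with even valuation outside $S$. It contains $\delta$, and the values of its elements are squares in $L$.

Let $\varepsilon\in V\setminus\{1,\delta\}$. By our assumption on $\delta$, there is an index $j$ such that $\varepsilon_j\notin\{1,\delta_j\}$ in $B_j^*/2$. Let $x_0$ be a root of $f_j$. There is an element $g\in\Gamma_{k(x_0)}$ which fixes $\sqrt{\delta(x_0)}$ and moves $\sqrt{\varepsilon(x_0)}$.

These properties are preserved if we multiply $g$ by an element of $\Gamma_L$. By (\ref{Gal}), we can therefore arrange the following:
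\begin{itemize}
\item the orbits of $g$ on $\Omega_{x_0}$ have sizes $1$, $1$, $m-2$;
\item the orbits of $g$ cut every other fibre into two parts, of sizes $2$ and $m-2$.
\end{itemize}
By Lemma \ref{lem indep}, we can then multiply $g$ by an element of $\Gamma_M$ so that $\chi_c(\theta)=1$ for every orbit $c$ which meets a fibre in $m-2$ points.

By Chebotarev's theorem, there is a good place $p_\varepsilon\notin S\cup T$ with a Frobenius element having all these properties. We take the $p_\varepsilon$ pairwise distinct. A unit of a non-dyadic local field becomes a square in an unramified extension of even degree. It follows that $\delta$ is a square in $A_{p_\varepsilon}$. On the other hand $\varepsilon$ is not, because of the orbits of size $1$.

By Proposition \ref{prop phi}(b), there is $d\in k^*$ with odd valuation at the places $p_\varepsilon$ and even valuation at all other places outside $S_0$. It is admissible, so $\delta\in W_d$ by Lemma \ref{lem delta}.

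Let $\eta\in B^*$ have its class in $W_d$, and let $p$ be one of the $p_\varepsilon$. The support $I$ of $\eta$ at $p$ is a union of fibres. By Lemma \ref{lem twist}, we have $\eta=\kappa_I$ in $A_p^*/2$. Suppose that $I\neq\emptyset$, and choose an orbit $c\subset I$ which meets a fibre in $m-2$ points. By (\ref{kappa fibres}), the class of $\theta$ in $A_c^*/2$ comes from $B_p^*$. Since $\theta$ is a unit, and $A_c$ is unramified of even degree over the corresponding factor of $B_p$, this class is trivial. This contradicts $\chi_c(\theta)=1$.

So $I=\emptyset$, and $\eta$ is a square in $A_{p_\varepsilon}$ for every $\varepsilon$. At the other places outside $S$, Lemma \ref{lem units} applies. Every prime of $B$ outside $S$ lies under an unramified prime of $A$, since $v(\disc F)\leq1$. Hence $\eta\in V$. The place $p_\varepsilon$ shows that $\eta\neq\varepsilon$. Therefore $\eta\in\{1,\delta\}$.
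\end{proof}

\subsection{The other classes}

Denote by $\overline W_d$ the image of $W_d$ in $A^*/B^*A^{*2}$.

\begin{prop}
\label{prop new}
Let $d$ be admissible, with $W_d\cap\overline B=\{1,\delta\}$. Suppose that $\varepsilon\in W_d$ and $j$ are such that neither $\varepsilon_j$ nor $\varepsilon_j\theta_j$ lies in $B_j^*A_j^{*2}$. Then there is an admissible $d'$ such that
$$W_{d'}\cap\overline B=\{1,\delta\}\qquad\text{and}\qquad\overline W_{d'}\subsetneq\overline W_d.$$
\end{prop}

\begin{proof}
Take $S$, $L$ and $M$ as in \S\ref{subsec gen}, and let $x_1$ be a root of $f_j$. We proceed in four steps.

\begin{itemize}
\item \emph{Choice of a place.} By (\ref{Gal}), there is $g\in\Gamma_L$ with orbits of sizes $2,m-2$ on $\Omega_x$ for each $x\neq x_1$, and with orbits $c_1,c_2,c_3$ of sizes $2,2,m-4$ on $\Omega_{x_1}$. The values of $N_{A/B}\theta$ and $N_{A/B}\varepsilon$ are squares in $L$. Hence, for every $x$,
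\begin{equation}
\label{sum zero}
\sum_{c\subset\Omega_x}\chi_c(\theta)=\sum_{c\subset\Omega_x}\chi_c(\varepsilon)=0.
\end{equation}
By Lemma \ref{lem indep}, we can multiply $g$ by an element of $\Gamma_M$ so that $\chi_c(\theta)=1$ on both orbits in $\Omega_x$ for each $x\neq x_1$, and so that
\begin{equation}
\label{vectors}
(\chi_{c_i}(\theta))_i=(1,1,0),\qquad(\chi_{c_i}(\varepsilon))_i=(0,1,1).
\end{equation}
Choose a good place $p\notin S\cup T$ with a Frobenius element having these properties. It splits completely in $L$. So the primes of $B$ above $p$ are indexed by the roots $x$ of $f$, and we denote them by $\mathfrak p_x$. All orbits have even size, so every unit of $B_p$ is a square in $A_p$.

\item \emph{Choice of the twist.} Let $K$ be $k$ or one of the fields $B_i$. The primes of $K$ above $p$ split in every quadratic extension of $K$ unramified outside $S$. By class field theory, for each such prime there is an element of $K^*$ which has odd valuation there, has even valuation at all other primes, and is a square at all places above $S$.

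We obtain in this way $\pi\in k^*$ for the prime $p$, and $\pi_x\in B^*$ for the prime $\mathfrak p_x$; the components of $\pi_x$ in the other factors of $B$ are $1$. Put $d':=d\pi$. It is admissible, because $\delta$ is a square in $A_p$.

For every $v\neq p$, we have
$$\Lambda_{d'}(k_v)=\Lambda_d(k_v)\qquad\text{and}\qquad\pi_x\in\Lambda_d(k_v).$$
This is clear for $v\in S$, and it follows from Lemma \ref{lem units} for $v\notin S$.

From now on, $\kappa_I$ denotes the local class at $p$ attached to $d'$. Let $\theta_x\in A_p^*/2$ be the class equal to $\theta$ on $\Omega_x$ and to $1$ elsewhere. In (\ref{kappa fibres}), the element $\gamma$ is a unit of $B_p$, hence a square in $A_p$. So
\begin{equation}
\label{pi kappa}
\pi_x\,\kappa_{\Omega_x}=\theta_x\quad\text{in }A_p^*/2.
\end{equation}

\item \emph{Reciprocity.} Let $\xi\in W_{d'}$, and let $I$ be its support at $p$. It has even cardinality, so $\xi=\kappa_I$ in $A_p^*/2$ by Lemma \ref{lem twist}. We show that $I$ is a union of fibres.

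At each place $v\neq p$, the classes $\xi$, $\varepsilon$ and $\pi_x$ lie in the same isotropic subgroup. By the reciprocity law,
$$\langle\xi,\varepsilon\rangle_p=\langle\xi,\pi_x\rangle_p=0.$$
We also have $\langle\xi,\kappa_{\Omega_x}\rangle_p=0$, since $\Lambda_{d'}(k_p)$ is isotropic. By (\ref{pi kappa}), it follows that $\langle\xi,\theta_x\rangle_p=0$. Lemma \ref{lem pairing} now gives
$$\sum_{c\subset I\cap\Omega_x}\chi_c(\theta)=0\quad\text{for every }x,\qquad\qquad\sum_{c\subset I}\chi_c(\varepsilon)=0.$$
For $x\neq x_1$, the first relation says that $I\cap\Omega_x$ is empty or equal to $\Omega_x$. By (\ref{sum zero}), these fibres then contribute nothing to the second relation. By (\ref{vectors}), the first relation for $x_1$ says that $c_1\subset I$ if and only if $c_2\subset I$. The second says that $c_2\subset I$ if and only if $c_3\subset I$. So $I$ is a union of fibres.

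\item \emph{Conclusion.} Put
$$\eta:=\xi\prod_{\Omega_x\subset I}\pi_x.$$
This class lies in $\Lambda_d(k_v)$ for $v\neq p$. By (\ref{pi kappa}), at $p$ it is equal to $\theta$ on $I$ and to $1$ elsewhere. This is the class of a unit, so $\eta\in W_d$ by Lemma \ref{lem units}. Thus $\overline W_{d'}\subset\overline W_d$.

The vector $(\chi_{c_i}(\eta))_i$ is $(0,0,0)$ or $(1,1,0)$. By (\ref{vectors}), $\eta\varepsilon$ is not a square in $A_p$. But the elements of $W_d\cap\overline B=\{1,\delta\}$ are squares in $A_p$. So $\eta\varepsilon\notin\overline B$, and the image of $\varepsilon$ does not lie in $\overline W_{d'}$.

Finally, suppose that $\xi\in\overline B$. Then $\eta\in\{1,\delta\}$ is a square in $A_p$. Since no $\theta_x$ is trivial, this forces $I=\emptyset$. Hence $\xi=\eta\in\{1,\delta\}$. Conversely, $\delta\in W_{d'}$ by Lemma \ref{lem delta}. \qedhere
\end{itemize}
\end{proof}

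\begin{theo}
\label{theo Sel}
Suppose that all components of $\delta\in B^*$ but one are equal to $1$, and let $\varphi$ be as in Proposition \ref{prop phi}. Then there is $d\in k^*$ such that $W_d$ is generated by $\delta$ and the image of $J_d[2](k)$.
\end{theo}

\begin{proof}
Start from Proposition \ref{prop old}, and apply Proposition \ref{prop new} as long as possible. The process stops because $\overline W_d$ is finite. We obtain $d$ such that $W_d\cap\overline B=\{1,\delta\}$, and such that every $\xi\in W_d$ has each component $\xi_j$ equal to $1$ or $\theta_j$ modulo $B_j^*A_j^{*2}$.

Given $\xi\in W_d$, let $I$ be the union of the fibres over the roots of those $f_j$ for which the second case occurs. This set is $\Gamma_k$-stable. By (\ref{kappa fibres}), the class $\xi\kappa_I$ lies in $W_d\cap\overline B=\{1,\delta\}$.
\end{proof}

\begin{cor}
\label{cor Kummer}
Assume $(\mathrm H_k)$, and let $\varphi$ and $d$ be as in Theorem \ref{theo Sel}. Then the class $\Cor_{B(u)/k(u)}(\delta,\varphi(u)-\tau)$ is split by $k(H_d)$.
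\end{cor}

\begin{proof}
By the theorem, the group $\Sha(J_d)[2]=W_d/\Lambda_d(k)$ has dimension at most $1$ over $\F_2$. By $(\mathrm H_k)$, the Cassels--Tate pairing is non-degenerate on the $2$-primary part of $\Sha(J_d)$. It is alternating because $H_d$ has a rational point (see \cite{PS}). So the dimension of $\Sha(J_d)[2]$ is even, hence zero. Therefore $\delta\in\Lambda_d(k)$, and we conclude by Proposition \ref{prop CV} and (\ref{bdelta}).
\end{proof}

\section{Rational extensions and unirationality}
\label{sec app}

\subsection{Brauer classes}

Let $\Delta\in k[t]$ be non-zero and squarefree. Put $B:=k[t]/(\Delta)$, and let $\tau$ be the class of $t$. For $\delta\in B^*$, put
$$\beta_\delta:=\Cor_{B(t)/k(t)}(\delta,t-\tau)\in\Br k(t).$$

\begin{theo}
\label{theo Br}
Assume $(\mathrm H_k)$. Let $\beta\in\Br k(t)$ be killed by $2$. Suppose that $\beta$ is unramified at the closed points of $\Aff^1_k$ where $\Delta\neq0$, and that $\beta$ is trivial over $k((1/t))$. Then there is a rational extension $k(w)/k(t)$ such that $\beta$ is split by $k(w)(\sqrt\Delta)$.
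\end{theo}

\begin{proof}
Let $\delta\in B^*$ represent the residues of $\beta$. The class $\beta-\beta_\delta$ is unramified on $\Aff^1_k$, so it comes from $\Br k$. Over $k((1/t))$ we have $\beta_\delta=(N_{B/k}\delta,t)$. Hence $\beta-\beta_\delta$ is trivial over $k((t^{-1/2}))$, and $\beta=\beta_\delta$.

We prove the conclusion for all $\Delta$ and all classes $\beta_\delta$, by induction on the number of components of $\delta$ different from $1$. If this number is zero, there is nothing to prove. Otherwise write $\delta=\delta'\delta''$, where $\delta'$ has one such component and $\delta''$ has one fewer than $\delta$. Write $\Delta=af$, with $a\in k^*$ and $f$ monic.

Apply Corollary \ref{cor Kummer} to $f$ and $\delta'$, and consider the rational extension defined by
$$t=\varphi(u),\qquad u=ad\,w^2.$$
In $k(w)^*/2$ we have $\Delta=aF(u)=d\,u\,F(u)$. So $k(w)(\sqrt\Delta)$ contains $k(H_d)$, and it splits $\beta_{\delta'}$.

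The square class of $\Delta$ in $k(w)$ is represented by the squarefree polynomial $\widetilde\Delta:=aF(ad\,w^2)$. Its algebra is
$$\widetilde B=A[w]/(ad\,w^2-\theta).$$
By Proposition \ref{prop phi}(c) and (d), exactly one field factor of $\widetilde B$ lies over each field factor of $B$. So $\delta''$ has the same number of non-trivial components in $\widetilde B$ as in $B$.

Let $\widetilde\tau$ be the class of $w$ in $\widetilde B$. Since $N_{A/k}\delta''$ is a square, (\ref{bdelta}) and the projection formula show that the image of $\beta_{\delta''}$ in $\Br k(w)$ is
$$\Cor_{A(w)/k(w)}(\delta'',ad\,w^2-\theta)=\Cor_{\widetilde B(w)/k(w)}(\delta'',w-\widetilde\tau).$$
The induction hypothesis applies to $\widetilde\Delta$ and this class, and gives the result.
\end{proof}

\subsection{Quadratic forms}

Let $q$ be a non-degenerate quadratic form over $k(t)$ of rank at least $4$. For a closed point $P$ of $\PP^1_k$, consider the following condition.

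\begin{quote}
$(\ast)_P$ \ Over $k(t)_P$, the form $q$ has a diagonalization in which three coefficients have valuations of the same parity.
\end{quote}

This condition always holds in rank at least $5$. It holds if $q$ is isotropic over $k(t)_P$, since $q$ then contains a form $\langle a,-a,a\rangle$. It is preserved by scaling and by rational extensions.

\begin{prop}
\label{prop iso}
Assume $(\mathrm H_k)$. Suppose that $q$ satisfies $(\ast)_P$ for every $P$, and that $q$ is isotropic over $k(t)_P$ for one rational point $P$. Then $q$ is isotropic over some rational extension of $k(t)$.
\end{prop}

\begin{proof}
We may assume that the given rational point is $\infty$. After multiplying $q$ by a polynomial, we may assume that at every $P\in\Aff^1_k$ it has a diagonalization with three unit coefficients. Gluing the corresponding local lattices, we obtain a quadratic form on $k[t]^n$, with generic fibre $q$, whose fibres all have rank at least $3$.

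\begin{itemize}
\item \emph{Reduction to rank $4$.} Suppose that $n\geq5$. By approximation at $\infty$, there is an $n\times4$ matrix $U_0$ over $k[t]$ such that $q\circ U_0$ is non-degenerate, and isotropic over $k((1/t))$. For $N$ large, the same is true of $q\circ U$, where $U=t^NU_0+U_1$ and $U_1$ is any matrix over $k$.

For $t_0\in\overline k$, consider the closed set of matrices $U_1$ for which $q\circ U$ has rank at most $2$ at $t_0$. It is always a proper subset. If $q$ is non-degenerate at $t_0$, it has codimension at least $2$. Indeed, the non-injective $n\times4$ matrices have codimension $n-3$. On the injective ones, pulling back $q$ defines a smooth morphism to the space of quaternary forms, in which the forms of rank at most $2$ have codimension $3$.

The form $q$ is degenerate at only finitely many $t_0$. So for general $U_1$, all fibres of $q\circ U$ have rank at least $3$. We replace $q$ by this subform.

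\item \emph{Rank $4$.} Replace $t$ by $t^2$. Over $k((1/t))$, the form $q$ is now isometric to an isotropic form defined over $k$. After scaling by a constant, we may assume that this form is $\langle1,-1,1,a\rangle$, whose Clifford algebra is split.

Let $\Delta$ be a squarefree polynomial representing the determinant of $q$, and let $\beta\in\Br k(t)$ be the class of its Clifford algebra. Then $\beta$ is killed by $2$, and it is trivial over $k((1/t))$. At a point $P\in\Aff^1_k$ where $\Delta\neq0$, three diagonal coefficients are units and the fourth has even valuation. So $\beta$ is unramified at $P$.

By Theorem \ref{theo Br}, there is a rational extension $k(w)$ such that $\beta$ is split by $k(w)(\sqrt\Delta)$. A quaternary form with trivial determinant and trivial Clifford invariant is hyperbolic. So $q$ is isotropic over $k(w)(\sqrt\Delta)$. A quaternary form which is isotropic over its discriminant extension is isotropic (see \cite{Lam} for these two facts). Hence $q$ is isotropic over $k(w)$. \qedhere
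\end{itemize}
\end{proof}

\begin{theo}
\label{theo HM}
Assume $(\mathrm H_k)$. Let $q$ be a non-degenerate quadratic form over $k(t)$, of any rank, whose Witt index over $k(t)_P$ is at least $r$ for every closed point $P$ of $\PP^1_k$. Then $q$ has Witt index at least $r$ over some rational extension of $k(t)$.
\end{theo}

\begin{proof}
The hypothesis is preserved by rational extensions. By splitting off hyperbolic planes one at a time, we reduce to $r=1$. In rank at least $4$, we apply Proposition \ref{prop iso}.

In rank $2$, isotropy is the vanishing of a class in $H^1(k(t),\mu_2)$. In rank $3$, it is the vanishing of a class in $\Br k(t)$. In both cases the class is unramified everywhere, hence constant. It vanishes over $k((1/t))$, so it is zero.
\end{proof}

\subsection{Families of quadrics and of homogeneous spaces}

\begin{theo}
\label{theo uni}
Assume $(\mathrm H_k)$. Let $X$ be a smooth projective integral $k$-variety with a morphism $X\to\PP^1_k$ whose generic fibre is a smooth quadric of dimension $e\geq2$. If $e=2$, assume that the fibres are split. Then $X$ is $k$-unirational if and only if $X(k)\neq\emptyset$, and this holds if and only if $X(k_v)\neq\emptyset$ for every place $v$.
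\end{theo}

\begin{proof}
The second equivalence is the known Hasse principle recalled in the introduction (\cite{CTSS}, \cite{Sko}). A unirational variety has a rational point. So suppose that $X(k)\neq\emptyset$, and let $q$ be a form defining the generic fibre.

We first check $(\ast)_P$. We need only consider the case where $e=2$ and $q$ has two binary residue forms at $P$. Let $E$ be the function field of a geometrically integral component of multiplicity one of the fibre. The completion of $k(X)$ along this component is an extension of $k(t)_P$ with ramification index $1$ and residue field $E$. The form $q$ is isotropic over it. By Springer's theorem, one of the residue forms is isotropic over $E$. This form is binary and $k(P)$ is algebraically closed in $E$, so it is isotropic over $k(P)$. Hence $q$ is isotropic over $k(t)_P$, and $(\ast)_P$ holds.

We may assume that $X$ has a rational point above $t=0$. Since $X$ is smooth, there is a $k[[s]]$-point of $X$ through it which is not contained in the fibre. After a change of the uniformizer $s$, we have $t=as^n$ on this arc, with $a\in k^*$ and $n\geq1$. This equation defines a rational extension $k(s)/k(t)$, and $q$ is isotropic over $k((s))$.

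By Proposition \ref{prop iso}, $q$ is isotropic over a rational extension $k(w)$ of $k(s)$. The quadric defined by $q$ is then rational over $k(w)$. Its function field is purely transcendental over $k$, and it contains $k(X)$.
\end{proof}

\begin{cor}
\label{cor homog}
Assume $(\mathrm H_k)$. Let $q$ be a non-degenerate quadratic form of rank $n$ over $k(t)$. Let $Z$ be one of the following homogeneous spaces of $\mathrm{SO}(q)$:
\begin{itemize}
\item the variety of totally isotropic subspaces of dimension $r<n/2$;
\item the variety of isometric embeddings into $q$ of a non-degenerate form $q'$ of rank $r<n$.
\end{itemize}
Suppose that $Z(k(t)_P)\neq\emptyset$ for every closed point $P$ of $\PP^1_k$. Then every integral $k$-variety fibred over $\PP^1_k$ with generic fibre $Z$ is $k$-unirational.
\end{cor}

\begin{proof}
The variety $Z$ has a point over an extension of $k(t)$ if and only if $q$, respectively $q\perp(-q')$, has Witt index at least $r$ there. By Theorem \ref{theo HM}, $Z$ has a point over a rational extension $k(w)$. Over this field it is dominated by $\mathrm{SO}(q)$, which is a rational variety by the Cayley transform.
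\end{proof}

\end{document}
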